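# Iitaka's conjecture in positive characteristic for fibres of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Iitaka's subadditivity conjecture, with Viehweg's refinement by the variation, for separable fibrations in characteristic $p>0$ whose geometric generic fibre has a smooth model of general type. For fibres with pseudoeffective canonical class we prove subadditivity of the numerical dimension and Kawamata's product formula. We also prove that the canonical volume is constant in smooth projective families. There is no restriction on $p$ or on the dimension, and no minimal models are used.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. A *fibration* is a surjective morphism $f\colon X\to Y$ of smooth projective $k$-varieties whose geometric generic fibre $X_\Bbbk$, where $\Bbbk=\overline{k(Y)}$, is integral. Put $d=\dim Y$ and $n=\dim X-d$, and assume both are positive.

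Let $F$ be a smooth projective $\Bbbk$-variety birational to $X_\Bbbk$. If the generic fibre is smooth, one can take $F=X_\Bbbk$. Iitaka's conjecture is the inequality
$$\kappa(X)\ge\kappa(Y)+\kappa(F).\tag{1}$$

### Previous results

In characteristic zero, (1) was proved by Viehweg [Vi] for $Y$ of general type, by Kawamata [Ka1] when $F$ has a good minimal model, and by Kollár [Ko] for $F$ of general type. Kawamata [Ka2] proved a product formula for volumes. Choi and Park [CP] used Okounkov bodies to prove the analogue of (1) for the numerical dimension of [BDPP]. Preprints of OpenAI from 2026 announce Iitaka subadditivity and abundance in characteristic zero; see [OAI] and the account in [HL]. We use none of these results.

In characteristic $p$, both Kodaira vanishing and the semipositivity of $f_*\omega_{X/Y}$ fail. Cascini, Ejiri, Kollár and Zhang [CEKZ] showed that (1) is false if $F$ is replaced by the scheme-theoretic generic fibre, and proposed (1) as the statement to expect. The main known results are the following.

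- Inequality (1) holds for $n=1$ (Chen–Zhang [CZ]), and for threefolds with smooth generic fibre when $p>5$ (Ejiri–Zhang [EZ]).
- It holds when $Y$ is of general type and the fibre has non-nilpotent Hasse–Witt matrix (Patakfalvi [P2]).
- It holds when $Y$ is of general type or an elliptic curve, and the canonical ring of the fibre is finitely generated and Frobenius stable in large degrees (Ejiri [E1], extending Patakfalvi's semipositivity theorem [P1]).
- Ejiri [E2] proved numerical versions for fibres with nef canonical divisor, and deduced (1) when $Y$ is of general type and $K_X$ is relatively semiample.

In arbitrary dimension, these results assume nefness, finite generation, or a condition on the action of Frobenius. We need none of these hypotheses.

### New results

The variation $\operatorname{Var}f$ is the least transcendence degree over $k$ of an algebraically closed field $k\subset k'\subset\Bbbk$ over which some variety birational to $F$ is defined.

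**Theorem A.** *Suppose that $F$ is of general type. For every divisor $D$ on $Y$ with $\kappa(Y,D)\ge0$,*
$$\kappa(X,K_{X/Y}+f^*D)\ \ge\ n+\max\{\kappa(Y,D),\operatorname{Var}f\}.$$
*In particular, Iitaka's inequality (1) holds.*

Write $\nu$ for the numerical dimension of the canonical divisor in the sense of [BDPP]; the definition is recalled in §2.

**Theorem B.** *Suppose that there is a birational morphism $F\to X_\Bbbk$ and that $K_F$ is pseudoeffective. Then $K_{X/Y}$ is pseudoeffective. If $K_Y$ is also pseudoeffective, then*
$$\nu(X)\ge\nu(Y)+\nu(F),\qquad \frac{\operatorname{vol}(K_X)}{(n+d)!}\ge\frac{\operatorname{vol}(K_Y)}{d!}\cdot\frac{\operatorname{vol}(K_F)}{n!}.$$

**Theorem C.** *Let $\mathcal X\to T$ be a smooth projective morphism of $k$-varieties with connected fibres, let $A$ be a relatively ample divisor, and let $\varepsilon\ge0$ be rational. Then $\operatorname{vol}(K_{\mathcal X_t}+\varepsilon A_t)$ is independent of the closed point $t\in T$. In particular, if one fibre is of general type, then all are.*

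Theorem C is an asymptotic form of Siu's invariance of plurigenera [Si]. The plurigenera themselves can jump in characteristic $p$ [Br].

We do not prove (1) when $0\le\kappa(F)<n$. Since $\kappa\le\nu$, Theorem B reduces that case to the abundance statement $\kappa(X)=\nu(X)$, provided $X_\Bbbk$ has a projective resolution.

### Method

The proofs rest on two statements about the single variety $F$.

First, a birational subalgebra of the canonical ring that is stable under the Cartier operator has full volume (§3). This replaces the extension theorems of characteristic zero. We subtract a small ample divisor $\delta B$ from a moving part, and use the Cartier operator to add back $\delta(B+K_F)$, one copy of $K_F$ at a time as in [Si]. The two occurrences of $B$ cancel in the volume to first order.

Second, some birational linear systems of pluricanonical forms have a basis satisfying contracting equations with coefficients in $\overline{\mathbb F}_p$ (§5). These equations prevent the basis from acquiring a pole in any degeneration. This replaces Hodge theory and moduli theory. It is a nonlinear relative of the theorem of Lange and Stuhler [LS] on Frobenius-periodic bundles.

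## 2. Preliminaries

In §§2, 3 and 5, $F$ is any smooth projective variety of dimension $n\ge1$ over an algebraically closed field $\Bbbk$ of characteristic $p$. We write $K=K_F$, $q=p^e$ and $\mathbf 1=(1,\dots,1)$.

### Moving parts

A *model* of a normal projective variety is a normal projective variety mapping birationally onto it. We omit pullbacks from the notation, and write $D\le D'$ if $D'-D$ is pseudoeffective. Intersection numbers of nef classes are monotone for this order.

For $0\ne V\subset H^0(L)$, let $P_V$ be the moving part of $V$. It is a base point free divisor on any model where the base ideal of $V$ is invertible. We have $P_{VV'}=P_V+P_{V'}$. We call $V$ *birational* if it defines a birational map onto its image.

We use the following standard facts on a normal projective variety of dimension $n$.

**(M1)** The algebra $\bigoplus_lH^0(lP_V)\subset\bigoplus_lH^0(lL)$ is finite over $\Bbbk[V]$.

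**(M2)** If $V$ is integral over a graded subalgebra $\bigoplus W_l\subset\bigoplus H^0(lL)$, then $lP_V\le P_{W_l}$ for sufficiently divisible $l$.

To see this, take homogeneous integral equations for a basis of $V$, and let $l$ be divisible by the degrees of their coefficients. Then $l\operatorname{ord}(V)\ge\operatorname{ord}(W_l)$ along every prime divisor of every model.

**(M3)** (Fujita approximation [Ta], [LM, Theorem 3.5], [KK].) If some $W_l$ is birational, then
$$\lim_l \frac{n!\dim W_l}{l^n}=\sup_l\,(P_{W_l}/l)^n,$$
where $l$ runs over the positive degrees with $W_l\ne0$.

**(M4)** The volume is continuous. For nef $P,Q$ we have Siu's inequality $\operatorname{vol}(P-Q)\ge P^n-nP^{n-1}Q$. The Hodge index theorem and the Khovanskii–Teissier inequalities hold. See [La, §§1.6, 2.2], and [Cu] for arbitrary fields. Together with (M3), they give
$$P^{n-1}D\ge (P^n)^{(n-1)/n}\operatorname{vol}(D)^{1/n}\qquad(P\text{ nef},\ D\text{ big}).$$

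For a big $\mathbb Q$-divisor $D$ and a nef and big divisor $G$, the positive intersection numbers are
$$\langle D^j\rangle G^{n-j}=\sup_l\,(P_{|lD|}/l)^jG^{n-j}.$$
If $K$ is pseudoeffective, $\nu(F)$ is the largest $j$ such that $\inf_{\varepsilon>0}\langle(K+\varepsilon G)^j\rangle G^{n-j}>0$. This does not depend on $G$, because a large multiple of any big divisor exceeds any given divisor by a $\mathbb Q$-effective one.

The next lemma is a variant of the orthogonality estimates in [BDPP, BFJ].

**Lemma 2.1.** *Let $G$ be nef and big, and let $c>0$. Let $Q_i\le P_i\le cG$, where $P_i,Q_i$ are nef $\mathbb Q$-divisors on models of $F$. Suppose that $\inf Q_i^n>0$ and $P_i^n-Q_i^n\to0$. Then $(P_i^j-Q_i^j)G^{n-j}\to0$ for every $j$.*

*Proof.* Drop the index $i$ and put $E=P-Q$. All monomials of degree $n$ in $P,Q,G$ are bounded above and below by positive constants. It suffices to show that $EP^aQ^bG^r\to0$ whenever $a+b+r=n-1$. We use induction on $r$.

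For $r=0$ these numbers are nonnegative and their sum is $P^n-Q^n$.

For $r>0$ put $(x,y)=xyP^aQ^bG^{r-1}$. By induction $(E,P)$ and $(E,Q)$ tend to $0$, and hence so does $(E,E)$. By the Hodge index theorem, the form
$$h(x,y)=\frac{(x,P)(y,P)}{(P,P)}-(x,y)$$
is positive semidefinite. Now $h(E,E)\to0$ and $h(G,G)$ is bounded. Cauchy–Schwarz gives $h(E,G)\to0$, so $(E,G)\to0$. ∎

### The Cartier operator

The Cartier operator $C=C_F$ acts on rational $n$-forms [BK, §1.3]. It is additive, preserves regular forms, and satisfies $C(g^p\omega)=gC(\omega)$. If $x=(x_1,\dots,x_n)$ is a separating transcendence basis and $dx=dx_1\wedge\dots\wedge dx_n$, then
$$C^e(x^\gamma dx)=\begin{cases}x^\beta dx&\text{if }\gamma+\mathbf 1=q(\beta+\mathbf 1)\text{ with }\beta\in\mathbb Z^n,\\0&\text{if there is no such }\beta.\end{cases}\tag{2}$$
For local coordinates, (2) applies termwise to power series. For every divisor $M$ we obtain maps $C^e\colon H^0(K+qM)\to H^0(K+M)$.

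Fix a very ample divisor $H$ on $F$. Call a divisor $M$ *positive* if $M-nH$ is very ample. Positive divisors are very ample, and their sums are positive. The following argument is due to Keeler [Ke].

**Lemma 2.2.** *If $M$ is positive and $E$ is effective, then $C^e\big(H^0(K+qM-E)\big)$ is a base point free subspace of $H^0(K+M)$ for $e\gg0$.*

*Proof.* Let $\mathcal G=\mathrm{Fr}^e_*\mathcal O(K+qM-E)$. By (2), the map $C^e\colon\mathcal G\to\mathcal O(K+M)$ is surjective once $q$ exceeds the multiplicity of $E$ at every point. For $1\le i\le n$ and $e\gg0$, Serre vanishing gives
$$H^i(\mathcal G(-iH))=H^i\big(K-E+q(M-iH)\big)=0.$$
So $\mathcal G$ is globally generated, by Castelnuovo–Mumford regularity. ∎

## 3. The volume theorem

Fix a divisor $A$ on $F$, and consider the bigraded domain
$$R=\bigoplus_{m,a\ge0}R_{m,a},\qquad R_{m,a}=H^0(mK+aA).$$
The Cartier operator gives additive maps
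$$\Phi\colon R_{pm+1,\,pa}\to R_{m+1,\,a},\qquad \Phi(t^ps)=t\,\Phi(s).$$

Let $W\subset R$ be a bigraded $\Bbbk$-subalgebra such that $W_{0,1}$ is base point free. In particular, $A$ is nef. Let $\overline W$ be the integral closure of $W$ in $R$. For rational $\varepsilon>0$ put
$$\operatorname{vol}_W(\varepsilon)=\sup\{(P_{W_{m,\varepsilon m}}/m)^n: m\ge1,\ \varepsilon m\in\mathbb Z,\ W_{m,\varepsilon m}\neq0\},$$
with $\sup\emptyset=0$. By (M2) and (M3),
$$\operatorname{vol}_W(\varepsilon)=\operatorname{vol}_{\overline W}(\varepsilon)\le\operatorname{vol}(K+\varepsilon A).$$

We say that $W$ is *adjoint at slope $\varepsilon$* if
$$t\,H^0(M)\subset\overline W_{m,a}\ \Longrightarrow\ t\,H^0(K+M)\subset\overline W_{m+1,a}\tag{3}$$
whenever $m\ge1$, $a=\varepsilon m$, $M$ is positive and $0\ne t\in H^0(mK+aA-M)$.

**Theorem 3.1.**

*(i) If $\operatorname{vol}_W(\varepsilon)>0$ and $W$ is adjoint at all slopes near $\varepsilon$, then $\operatorname{vol}_W(\varepsilon)=\operatorname{vol}(K+\varepsilon A)$.*

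*(ii) If $\operatorname{vol}_W$ is not identically zero and $W$ is adjoint at all slopes, then this equality holds for all rational $\varepsilon>0$.*

*Proof.* Fix $B$ such that $B$ and $B+K$ are positive. Put $D=K+\varepsilon A$ and $G=B+D$. Then $G$ is ample.

We begin with a construction used in both parts. Let $P=P_{W_{m,\varepsilon m}}/m$. Let $\delta>0$ be rational, with $P-\delta B$ big and $W$ adjoint at all slopes in $[\varepsilon/(1+\delta),\varepsilon]$. For sufficiently divisible $l$ put
$$U=H^0(l(P-\delta B))\subset H^0(F,lD-l\delta B),\qquad Q=P_U/l.$$
Then $Q\le P\le D\le G$.

By (M1), $U\cdot H^0(l\delta B)\subset H^0(lP)\subset\overline W$. For $0\le j\le l\delta$, the divisor
$$l\delta B+jK=(l\delta-j)B+j(B+K)$$
is positive. So we may apply (3) $l\delta$ times to each $t\in U$, and we obtain
$$U\cdot H^0(l\delta(B+K))\subset\overline W_{l(1+\delta),\,l\varepsilon}.$$
Since $B+K$ is ample, it follows that
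$$\operatorname{vol}_W\big(\varepsilon/(1+\delta)\big)>0.\tag{4}$$
Multiplying the inclusion by $(W_{0,1})^{l\delta\varepsilon}$ returns us to slope $\varepsilon$, and gives
$$(1+\delta)^n\operatorname{vol}_W(\varepsilon)\ge(Q+\delta G)^n\ge Q^n+n\delta\,Q^{n-1}G.\tag{5}$$

(i) Put $\mu=\operatorname{vol}_W(\varepsilon)$ and let $\delta\to0$. For each $\delta$ choose $P$ with $P^n\ge\mu-\delta^2$. Since $P^{n-1}B\le G^{n-1}B$, Siu's inequality shows that $P-\delta B$ is big for small $\delta$. By (M3) we can choose $l$ with
$$Q^n\ge P^n-n\delta\,P^{n-1}B-\delta^2.$$
Thus $P^n-Q^n\to0$, and Lemma 2.1 gives $Q^{n-1}G=P^{n-1}G+o(1)$. Substitute in (5) and use $G-B=D$:
$$(1+\delta)^n\mu\ \ge\ \mu+n\delta\,P^{n-1}D+o(\delta).$$
By (M4), $P^{n-1}D\ge\mu^{(n-1)/n}\operatorname{vol}(D)^{1/n}+o(1)$. Comparing the terms of order $\delta$ gives $\mu\ge\mu^{(n-1)/n}\operatorname{vol}(D)^{1/n}$. Hence $\mu\ge\operatorname{vol}(D)$.

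(ii) The set $J=\{\varepsilon:\operatorname{vol}_W(\varepsilon)>0\}$ is nonempty. It is closed upwards, by multiplication with $W_{0,1}$. By (i), it suffices to show that $J$ contains each rational $\varepsilon_0>0$ for which $K+\varepsilon_0A$ is big.

Fix $\varepsilon_1\in J$ with $\varepsilon_1\ge\varepsilon_0$. For $\varepsilon\in J\cap[\varepsilon_0,\varepsilon_1]$, part (i) lets us choose $P$ with $P^n\ge\frac12\operatorname{vol}(K+\varepsilon_0A)$. Also $P\le B+K+\varepsilon_1A$. By Siu's inequality, there is a $\delta>0$ independent of $\varepsilon$ such that $P-\delta B$ is big. By (4), $\varepsilon/(1+\delta)\in J$. Starting from $\varepsilon_1$ and iterating, we find $\varepsilon_0\in J$. ∎

We will verify (3) in two situations, using the following observation in both. Suppose that $tH^0(M)\subset\overline W_{m,a}$, with $M$ positive. Then $tH^0(M)$ is integral over some finitely generated bigraded subalgebra $W'\subset W$. Since $M$ is very ample, the module
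$$\mathcal N=\bigoplus_{l\ge0}t^lH^0(K+lM)\subset R$$
is finite over $\Bbbk[tH^0(M)]$. Therefore
$$\mathcal N\text{ lies in a finitely generated }W'\text{-submodule of }R.\tag{6}$$

**Lemma 3.2.** *Suppose that $W$ is $\Phi$-stable and $\operatorname{Frac}W=\operatorname{Frac}R$. Suppose also that for every $(m,a)$ of slope $\varepsilon$ and every $(m',a')$, we have $W_{lm-m',\,la-a'}\ne0$ for some $l>0$. Then $W$ is adjoint at slope $\varepsilon$.*

*Proof.* Assume the left side of (3). By (6) there is a nonzero $c\in W$ with $c\,\mathcal N\subset W$. We may take $c$ homogeneous. Multiplying by an element of $W$, we may assume that its degree is $(lm,la)$.

Let $E=\operatorname{div}(c)$ and $q\ge l$. For $u\in H^0(K+qM-E)\subset H^0(K+qM)$, the section $ut^l/c$ of $K+(q-l)M$ is regular. Hence
$$t^qu=c\cdot t^{q-l}(ut^l/c)\in c\,\mathcal N\subset W.$$
It follows that $t\,C^e(u)=\Phi^e(t^qu)\in W$. For $e\gg0$, the sections $C^e(u)$ form a base point free subspace of $H^0(K+M)$, by Lemma 2.2. Now (M1) gives $tH^0(K+M)\subset\overline W$. ∎

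## 4. Proof of Theorem C

By joining points of $T$ by curves, we may assume that $T$ is a smooth affine curve. It suffices to compare a closed fibre $F=\mathcal X_0$ with the generic fibre $\mathcal X_{\rm gen}$. We may assume that $A$ is relatively very ample, and that $y$ is a local parameter at $0$ with $dy$ generating $\omega_T$.

Let $W_{m,a}$ be the image of $H^0(\mathcal X,mK_{\mathcal X/T}+aA)$ in $H^0(F,mK+aA)$. The direct image of this line bundle on $T$ is locally free, and its fibre at $0$ injects into $H^0(F,mK+aA)$. So
$$\dim W_{m,a}=h^0(\mathcal X_{\rm gen},\,mK_{\mathcal X_{\rm gen}}+aA).\tag{7}$$
The space $W_{0,1}$ embeds $F$, and $W_{1,a}\neq0$ for large $a$. Hence $\operatorname{Frac}W=\operatorname{Frac}R$. By (2) in local coordinates $(x,y)$, the operator
$$s\longmapsto C_{\mathcal X}(y^{p-1}s\wedge dy)/dy$$
restricts to $\Phi$ on $F$. So $W$ is $\Phi$-stable.

Let $\varepsilon_0=\inf\{\varepsilon\ge0:K_{\mathcal X_{\rm gen}}+\varepsilon A\text{ is big}\}$, and let $\varepsilon>\varepsilon_0$. By (7) and Kodaira's lemma, Lemma 3.2 applies at slope $\varepsilon$. For large divisible $m$, the space $W_{m,\varepsilon m}\supset W_{m,\varepsilon m-1}W_{0,1}$ is birational. By (7), (M3) and Theorem 3.1(i),
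$$\operatorname{vol}(K_{\mathcal X_{\rm gen}}+\varepsilon A)=\operatorname{vol}_W(\varepsilon)=\operatorname{vol}(K_F+\varepsilon A).$$
By continuity, the outer terms also agree at $\varepsilon_0$. If $\varepsilon_0>0$, both vanish at $\varepsilon_0$, and hence on $[0,\varepsilon_0]$. ∎

## 5. Pluricanonical forms that never acquire poles

In this section $F$ is of general type and $R(F)=\bigoplus_m H^0(mK)$. Call a graded $\Bbbk$-subalgebra $W\subset R(F)$ *admissible* if it is $\Phi$-stable and has the same fraction field as $R(F)$. The second condition means that some $W_m$ is birational and that $W_m\ne0$ for all large $m$. The ring $R(F)$ itself is admissible.

**Proposition 5.1.** *There is an integer $m_0$, depending only on $F$, such that $W_m$ is birational for every admissible $W$ and every $m\ge m_0$.*

*Proof.* Apply Lemma 3.2 and Theorem 3.1(i) with $A=0$ and $W_{m,a}=W_m$. Together with (M3), they give
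$$\lim_m n!\dim W_m/m^n=\operatorname{vol}(K).\tag{8}$$

Fix local coordinates $x$ at a point of $F$. For a nonzero form $s=g\,(dx)^m$, let $\operatorname{in}(s)\in\mathbb N^n$ be the lexicographically least exponent in the power series $g$. The pairs $(\operatorname{in}(s),m)$ with $0\ne s\in W_m$ form a semigroup. It generates $\mathbb Z^{n+1}$, because the $x_i$ and $dx$ are ratios of homogeneous elements of $W$.

The Okounkov body of $W$ is the closure of $\bigcup_m\operatorname{in}(W_m)/m$, and its Euclidean volume is $\lim\dim W_m/m^n$ [KK, LM]. By (8), it equals the Okounkov body $\Delta$ of $R(F)$. By [KK, Theorem 1.6], for each compact subset $\Theta$ of the interior $\Delta^\circ$ we have
$$l\Theta\cap\mathbb Z^n\subset\operatorname{in}(W_l)\qquad(l\gg0).\tag{9}$$

The bound on $l$ in (9) may depend on $W$. We use $\Phi$ to remove this dependence. For $m\ge2$ let
$$\Sigma_m=\{\beta\in\mathbb Z^n:\beta+\mathbf 1\in(m-1)\Delta^\circ\}.$$
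If $\beta\in\Sigma_m$ and $e\gg0$, then (9) gives $s\in W_{q(m-1)+1}$ with $\operatorname{in}(s)=q(\beta+\mathbf 1)-\mathbf 1$. By (2), $\operatorname{in}(\Phi^es)=\beta$. Thus $\Sigma_m\subset\operatorname{in}(W_m)$ for every admissible $W$.

Choose $m_0$ so that for all $m\ge m_0$, the differences of points of $\Sigma_m$ generate $\mathbb Z^n$ and
$$n!\operatorname{vol}_{\mathbb R^n}(\operatorname{conv}\Sigma_m)>\tfrac12m^n\operatorname{vol}(K).$$
The dimension of $(W_m)^l$ is at least the number of $l$-fold sums of elements of $\Sigma_m$. This number is asymptotic to $l^n\operatorname{vol}_{\mathbb R^n}(\operatorname{conv}\Sigma_m)$ [KK]. So the image of the map defined by $W_m$ has dimension $n$ and degree greater than $\frac12m^n\operatorname{vol}(K)$.

The degree of the map times the degree of its image is $P_{W_m}^n\le m^n\operatorname{vol}(K)$. Hence the map has degree one. ∎

Extend $\Phi$ to rational forms by $\Phi(g\eta^{pm+1})=C(g\eta)\,\eta^m$, where $\eta$ is any nonzero rational $n$-form. Given a real valuation $v$ of the field $\Bbbk(F)$ and such a form $\eta$, put $v(g\eta^m)=v(g)$. We call this function a *Cartier valuation* if
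$$v(\Phi s)\ge v(s)/p$$
whenever $\Phi s$ is defined. The valuation $v$ need not be trivial on $\Bbbk$, but it is automatically trivial on $\overline{\mathbb F}_p$.

**Theorem 5.2.** *There are nonzero forms $s_1,\dots,s_r\in R(F)$, of degrees $m_0$ and $m_0+1$, with the following properties.*

*(a) The forms of each of the two degrees span a birational linear system.*

*(b) We have $v(s_i)\ge0$ for all $i$ and every Cartier valuation $v$.*

*Proof.* Choose an admissible $W$ for which $V=W_{m_0}\oplus W_{m_0+1}$ has the least possible dimension. Let $b_1,\dots,b_r$ be a homogeneous basis of $V$, and put $m_i=\deg b_i$. By Proposition 5.1, every homogeneous basis of $V$ satisfies (a). We will find one that satisfies (b).

*Step 1: the space $V$ reproduces itself with a contraction.* A *word* is a formal expression built from letters $\xi_1,\dots,\xi_r$ by taking products and by applying $\Phi$ to words of degree $\equiv1\pmod p$. A word has a degree and a weight. Both are additive in products, and
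$$\deg\xi_i=\operatorname{wt}\xi_i=m_i,\qquad \deg\Phi w=\frac{\deg w+p-1}{p},\qquad\operatorname{wt}\Phi w=\frac{\operatorname{wt}w}{p}.$$
Thus $\operatorname{wt}w\le\deg w$, with strict inequality if $\Phi$ occurs in $w$. Write $w(s)$ for the value of $w$ at a tuple $s=(s_i)$ with $s_i\in W_{m_i}$.

For $\theta<1$, let $W^\theta$ be the span of $1$ and of all $w(b)$ with $\operatorname{wt}w\le\theta\deg w$. It is a $\Phi$-stable graded subalgebra of $W$.

Take a rational $n$-form $\omega$ with $C\omega\ne0$. Since $\Bbbk[V]$ has the same fraction field as $R(F)$, we can write $\omega=u'/z^p$ with homogeneous $u',z\in\Bbbk[V]$. Then $\Phi(u')=zC\omega\ne0$. So $\Phi(u)\neq0$ for some monomial $u$ in the $b_i$.

For $\theta$ close to $1$, the algebra $W^\theta$ contains $\Phi(u)V$, and is therefore admissible. By minimality, $V\subset W^\theta$.

Hence for $m\in\{m_0,m_0+1\}$ there is a finite set $\mathcal W_m$ of words, of degree $m$ and weight less than $m$, whose values at $b$ span $W_m$. Enlarge $\mathcal W_m$ so that it is closed under replacing any single occurrence of a letter by a letter of the same degree. A word is additive and semilinear in each occurrence of a letter. Consequently the values $w(s)$, for $w\in\mathcal W_m$, span $W_m$ for *every* homogeneous basis $s$ of $V$.

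*Step 2: a fixed point with constant coefficients.* Consider the equations
$$s_i=\sum_{w\in\mathcal W_{m_i}}c_{i,w}\,w(s)\qquad(1\le i\le r).\tag{10}$$
We claim that they have a solution in which $s$ is a basis and all $c_{i,w}$ lie in $\overline{\mathbb F}_p$.

Let $q=p^e$, where $e$ is at least the number of occurrences of $\Phi$ in each of our words. Write
$$s_i=\sum_{j:\,m_j=m_i}z_{ij}^{\,q}\,b_j,$$
and give the variable $z_{ij}$ weight $m_i$. The coordinates $w_j(z)$ of $w(s)$ in the basis $b$ are polynomials in $z$, weighted homogeneous of degree $q\operatorname{wt}w$. The equations (10) become
$$z_{ij}^{\,q}=\sum_wc_{i,w}\,w_j(z).$$
They define a closed subscheme $\mathcal Z\subset\mathbb A_z\times\mathbb A_c$ over $\Bbbk$.

In each equation, the right side has smaller weighted degree in $z$ than the left side. So the monomials in $z$ with all exponents less than $q$ generate $\mathcal O(\mathcal Z)$ as a $\Bbbk[c]$-module. Thus $\mathcal Z\to\mathbb A_c$ is finite.

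Let $\mathcal Z^\circ\subset\mathcal Z$ be the open set where $s$ is a basis. For a fixed basis $s$, the equations are linear in $c$. There are $\dim\mathbb A_z$ of them, and they have full rank by Step 1. Hence $\dim\mathcal Z^\circ=\dim\mathbb A_c$.

It follows that $\mathcal Z^\circ\to\mathbb A_c$ is dominant. Its image contains a dense open set, and hence a point with coordinates in the infinite field $\overline{\mathbb F}_p$. This proves the claim.

*Step 3: integrality.* Take a solution as in Step 2 and a Cartier valuation $v$. Put $\rho=\min_i v(s_i)/m_i$. Induction on words gives $v(w(s))\ge\rho\operatorname{wt}w$. If $\rho<0$, then (10) gives
$$v(s_i)\ge\min_{w\in\mathcal W_{m_i}}\rho\operatorname{wt}w>\rho\,m_i$$
for every $i$. This contradicts the definition of $\rho$. ∎

## 6. Proof of Theorem A

We return to the notation of the introduction. The field
$$\Lambda=\Bbbk(F)=k(X)\otimes_{k(Y)}\Bbbk$$
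is algebraic over $k(X)$. Since $k(X)/k(Y)$ is separable, rational sections of $\omega_{X/Y}$ give rational $n$-forms on $F$.

The next two lemmas will also be used in §7. In them, either $A=0$, or $F\to X_\Bbbk$ is a morphism and $A$ is a divisor on $X$, pulled back to $F$.

Let $Z\subset X$ be a prime divisor, and let $v$ be an extension of $\operatorname{ord}_Z$ to $\Lambda$. Choose generators $\eta$ of $\omega_{X/Y}$ and $\alpha$ of $\mathcal O(A)$ at the generic point of $Z$. Put
$$v(g\,\eta^m\alpha^a)=v(g)\qquad(g\in\Lambda).$$
For a $\mathbb Q$-divisor $\Gamma$ on $X$, let $v(\Gamma)$ be the coefficient of $Z$ in $\Gamma$. Let $\mathcal V$ be the set of all such $v$ for which $Z$ is *vertical*, meaning $f(Z)\ne Y$. We allow $f(Z)$ to have any positive codimension.

**Lemma 6.1.** *Every $v\in\mathcal V$ satisfies $v(\Phi s)\ge v(s)/p$.*

*Proof.* Define $\psi\colon\Lambda\to\Lambda$ by $C_F(g\eta)=\psi(g)\eta$. We must show that $v(\psi g)\ge v(g)/p$. Since $Z$ is vertical, $v(\Bbbk^*)=\mathbb Q=v(\Lambda^*)$. Also $\psi(bg)=b^{1/p}\psi(g)$ for $b\in\Bbbk$. So it suffices to show that $v(g)\ge0$ implies $v(\psi g)\ge0$.

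Let $y_1,\dots,y_d$ be étale coordinates on $Y$ near the generic point of $f(Z)$. For a rational section $\omega$ of $\omega_{X/Y}$ on $X$, we have
$$C_F(\omega)=\sum_{0\le\beta_i<p}y^{\beta/p}\;C_X\big(y^{(p-1)\mathbf 1-\beta}\,\omega\wedge dy\big)\big/dy.\tag{11}$$
Indeed, let $x$ be a separating transcendence basis of $k(X)/k(Y)$. Both sides are additive and $p^{-1}$-linear over $k(X)$. By (2), they agree on the forms $x^\gamma y^{\beta'}dx$ with all exponents in $\{0,\dots,p-1\}$.

Let $S\subset\Lambda$ be the ring generated by $\mathcal O_{X,Z}$ and $\{b\in\Bbbk:v(b)\ge0\}$. Then $v\ge0$ on $S$. Since $C_X$ preserves regular forms, (11) gives $\psi(S)\subset S$. Since $Z$ is vertical, any finitely many elements of $\Lambda$ lie in $b^{-1}S$ for some $b\in\Bbbk^*$.

Now suppose that $v(g)\ge0$, but that $u=\psi(g)$ has $v(u)<0$. The valuation ring of $v$ is a localization of the integral closure $\widetilde{\mathcal O}$ of $\mathcal O_{X,Z}$ in $\Lambda$. So there is $h\in\widetilde{\mathcal O}$ with $v(h)=0$ and $hg,\ hg/u\in\widetilde{\mathcal O}$. Replacing $g$ by $h^pg$, and hence $u$ by $hu$, we may assume that $g$ and $g/u$ lie in $\widetilde{\mathcal O}$.

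The ring $\mathcal B=\mathcal O_{X,Z}[g,g/u]$ is then finite over $\mathcal O_{X,Z}$, so $\mathcal B\subset b^{-1}S$ for some $b\in\Bbbk^*$. For $h'\in\mathcal B$ we have
$$\psi\big(g\,(h'g/u)^p\big)=gh'.$$
Hence $g\mathcal B\subset\psi(g\mathcal B)$, and $u\in\psi^e(\mathcal B)\subset b^{-1/p^e}S$ for every $e\ge1$. Letting $e\to\infty$ gives $v(u)\ge0$, a contradiction. ∎

**Lemma 6.2.** *Let $0\ne s\in H^0(F,mK+aA)$, and let $\Gamma$ be an effective vertical $\mathbb Q$-divisor with $v(s)\ge-v(\Gamma)$ for all $v\in\mathcal V$. Let $\pi\colon X'\to X$ be the normalization of $X$ in a finite subextension of $\Lambda$ over which $s$ is defined. Then $s$, viewed as a rational section of $\pi^*(mK_{X/Y}+aA)$, satisfies $\operatorname{div}(s)+\pi^*\Gamma\ge0$.*

*Proof.* Only the divisors dominating $Y$ need to be checked. Let $v$ extend $\operatorname{ord}_Z$, where $f(Z)=Y$. Then $v$ is a positive multiple of the order along a prime divisor of the normalization $\sigma\colon\widetilde X_\Bbbk\to X_\Bbbk$. At the generic point of that divisor, $\widetilde X_\Bbbk$ is smooth and the map to $F$ is defined. So $s$ is a regular twisted pluricanonical form there.

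The line bundle $\omega_{X/Y}$ restricts to the dualizing sheaf of $X_\Bbbk$, and finite duality gives $\sigma_*\omega_{\widetilde X_\Bbbk}\subset\omega_{X_\Bbbk}$. Hence $v(s)\ge0$. ∎

For a line bundle $L$ on $X$, every section of $\pi^*L$ is integral over $\bigoplus_jH^0(X,jL)$, because the coefficients of its minimal polynomial are regular. In particular, $\kappa(X',\pi^*L)=\kappa(X,L)$.

**Proof of Theorem A.** Put
$$I_m=\{s\in H^0(F,mK):v(s)\ge0\text{ for all }v\in\mathcal V\}.$$
Then $I=\bigoplus I_m$ is a $k$-algebra. By Lemma 6.1, it is $\Phi$-stable and contains the forms of Theorem 5.2.

Let $\mathcal M\subset\Lambda$ be the field of ratios of elements of $I$ of equal degree, and put $k_0=\mathcal M\cap\Bbbk$. By Theorem 5.2(a), the fields $\mathcal M$ and $\Bbbk$ generate $\Lambda$.

*Claim: $\mathcal M$ and $\Bbbk$ are linearly disjoint over $k_0$.*

Choose nonzero $s\in I_{m_0+1}$ and $s'\in I_{m_0}$, and put $\eta_0=s/s'$. Define $\psi_0$ by $C(g\eta_0)=\psi_0(g)\eta_0$. It is a surjective map $\Lambda\to\Lambda$. If $g\in\mathcal M$, then $g\eta_0=u/z^p$ with homogeneous $u,z\in I$, and $C(g\eta_0)=\Phi(u)/z$. Hence $\psi_0(\mathcal M)\subset\mathcal M$. Therefore
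$$[g,h]=\psi_0^e(gh)^q$$
is a nondegenerate $\Lambda^q$-bilinear pairing on $\Lambda$ that takes $\mathcal M\times\mathcal M$ into $\mathcal M$. Moreover, $\mathcal M$ spans $\Lambda$ over $\Lambda^q$, because its span is a field containing $\mathcal M$ and $\Bbbk$.

Suppose that $g=\sum a_ig_i$, where $g,g_i\in\mathcal M$, $a_i\in\Bbbk$, and the $g_i$ are linearly independent over $\Bbbk$. For large $q$, the $g_i$ are also independent over $\Lambda^q$. Otherwise, take a minimal subset that is dependent over every $\Lambda^q$. Its normalized relation is unique for large $q$, so it has coefficients in $\bigcap_q\Lambda^q=\Bbbk$, which is impossible.

We can therefore choose $h_j\in\mathcal M$ such that the square matrix $([g_i,h_j])$ is invertible. The equations $[g,h_j]=\sum_ia_i[g_i,h_j]$ and Cramer's rule give $a_i\in\mathcal M\cap\Bbbk=k_0$. This proves the claim.

Take a subfield of $\mathcal M$ that is finitely generated over $k_0$ and generates $\Lambda$ over $\Bbbk$. By the claim, a $k_0$-variety with this function field becomes birational to $F$ over $\Bbbk$. Thus
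$$\operatorname{trdeg}_kk_0\ge\operatorname{Var}f.$$

Let $k_1\subset k(Y)$ be the field of ratios of sections of multiples of $D$. It has transcendence degree $\kappa(Y,D)$ over $k$. Since $\mathcal M$ contains $n$ elements that are algebraically independent over $\Bbbk$,
$$\operatorname{trdeg}_k(\mathcal Mk_1)\ge n+\operatorname{trdeg}_k(k_0k_1)\ge n+\max\{\operatorname{Var}f,\kappa(Y,D)\}.$$

Choose a transcendence basis of $\mathcal Mk_1$ from $\mathcal M\cup k_1$. Choose $\pi\colon X'\to X$ so that $s'$ and the finitely many forms involved in this basis are defined on $X'$. By Lemma 6.2, each basis element is a ratio of sections of a multiple of $\pi^*K_{X/Y}$ or of $\pi^*f^*D$. Both divisors have effective multiples. So each basis element is also a ratio of sections of a multiple of their sum. Hence
$$\kappa(X,K_{X/Y}+f^*D)=\kappa\big(X',\pi^*(K_{X/Y}+f^*D)\big)\ge\operatorname{trdeg}_k(\mathcal Mk_1).$$
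This is the stated inequality. Taking $D=K_Y$ gives (1), which is trivial if $\kappa(Y)=-\infty$. ∎

## 7. Proof of Theorem B

Choose an ample divisor $H_Y$ on $Y$ and a very ample divisor $A$ on $X$ such that $A-f^*H_Y$ is ample. On $F$, the divisor $A$ is base point free and big. Let $R$ be the bigraded ring of §3.

*Step 1: sections with arbitrarily small poles have full volume.* For an effective vertical $\mathbb Q$-divisor $\Gamma$ on $X$, let $R^\Gamma$ be the $\Bbbk$-span of the homogeneous $s\in R$ with $v(s)\ge-v(\Gamma)$ for all $v\in\mathcal V$. Every homogeneous $s$ satisfies this bound for some $\Gamma$, since it is a rational section on a finite cover of $X$. We have
$$R^\Gamma R^{\Gamma'}\subset R^{\Gamma+\Gamma'},\qquad\Phi(R^\Gamma)\subset R^{\Gamma/p},$$
the second inclusion by Lemma 6.1. Define
$$W=\bigcup_\Gamma\ \bigcap_{r\in\mathbb Q_{>0}}R^{r\Gamma}.$$
This is a bigraded subalgebra of $R$. The space $W_{0,1}$ contains $H^0(X,A)$, so it is base point free.

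Since $A$ is big on $F$, there is a nonzero $s\in R_{1,a}$ for some $a$. Multiply $s$ by a section of a multiple of $A$ on $X$ that cancels its vertical poles. The result is a nonzero element of some $W_{1,a'}$. Hence $\operatorname{vol}_W(a'+1)>0$.

We now check (3) at every slope. Suppose that $tH^0(M)\subset\overline W$, and take $W'$ and $\mathcal N$ as in (6). Choose $\Gamma$ such that the algebra generators of $W'$ lie in every $R^{r\Gamma}$, and the module generators in (6) lie in $R^\Gamma$. Then $W'\subset R^\Gamma$, so $\mathcal N\subset R^{2\Gamma}$. Applying $\Phi^e$ gives
$$t\,C^e\big(H^0(K+qM)\big)\subset R^{2\Gamma/q}.$$
The spaces $C^e(H^0(K+qM))$ decrease with $e$. They therefore stabilize to a subspace $U$, which is base point free by Lemma 2.2. Thus $tU\subset W$, and (M1) gives (3).

By Theorem 3.1(ii), $\operatorname{vol}_W(\varepsilon)=\operatorname{vol}(K_F+\varepsilon A)>0$ for every rational $\varepsilon>0$. Apply Lemma 2.1 to $P_{W_{m,\varepsilon m}}/m\le P_{R_{m,\varepsilon m}}/m$, with $m$ running through large factorials. For $0\le j\le n$ we get
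$$\sup_m\,(P_{W_{m,\varepsilon m}}/m)^jA^{n-j}=\langle(K_F+\varepsilon A)^j\rangle A^{n-j}.\tag{12}$$

*Step 2: descent to $X$.* Put $L=K_{X/Y}+2\varepsilon A$, and let $V=W_{m,\varepsilon m}\ne0$. By the definition of $W$, we have $V\subset R^\Gamma$ for some $\Gamma$ so small that $m\varepsilon A-\Gamma$ is ample. So $V$ lies in the span $V'$ of finitely many $s_i\in R_{m,\varepsilon m}$ with $v(s_i)\ge-v(\Gamma)$ for all $v\in\mathcal V$.

For sufficiently divisible $l$, choose $0\ne u\in H^0(X,lm\varepsilon A)$ with $\operatorname{div}(u)\ge l\Gamma$. By Lemma 6.2, the $s_i^lu$ are regular sections of $lmL$ on a finite cover of $X$. They are therefore integral over the section ring of $lmL$ on $X$. In particular, $L$ has an effective multiple. Since $\varepsilon$ is arbitrary, $K_{X/Y}$ is pseudoeffective.

On $F$, the span of the $s_i^lu$ has moving part $lP_{V'}\ge lP_V$. Apply (M2) to the $\Bbbk$-algebra generated by the restriction to $F$ of the section ring of $lmL$. For sufficiently divisible $l'$, the divisor $P=P_{|l'L|}/l'$ on a model of $X$ then satisfies
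$$P|_F\ge P_V/m,\tag{13}$$
where $P|_F$ denotes its pullback to a model of $F$.

*Step 3: intersection numbers.* Assume that $K_Y$ is pseudoeffective. For sufficiently divisible $l$, let $N=P_{|l(K_Y+\varepsilon H_Y)|}/l$, a divisor on a model of $Y$. We have
$$K_X+3\varepsilon A=L+f^*(K_Y+\varepsilon H_Y)+\varepsilon(A-f^*H_Y).$$
So $K_X+3\varepsilon A$ is big, and a multiple of $P+N$ is the moving part of a linear subsystem of the same multiple of $K_X+3\varepsilon A$. The classes $P$, $N$, $A$ and $H_Y$ are nef. For $0\le i\le d$ and $0\le j\le n$, we get
$$\begin{aligned}\langle(K_X+3\varepsilon A)^{i+j}\rangle A^{n+d-i-j}&\ge(P+N)^{i+j}A^{n-j}H_Y^{d-i}\\&\ge\binom{i+j}{i}\big((P|_F)^jA^{n-j}\big)\big(N^iH_Y^{d-i}\big).\end{aligned}$$
Take suprema, using (12) and (13):
$$\langle(K_X+3\varepsilon A)^{i+j}\rangle A^{n+d-i-j}\ge\binom{i+j}{i}\Big(\langle(K_F+\varepsilon A)^j\rangle A^{n-j}\Big)\Big(\langle(K_Y+\varepsilon H_Y)^i\rangle H_Y^{d-i}\Big).$$

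Now let $\varepsilon\to0$. The choice $(i,j)=(\nu(Y),\nu(F))$ gives $\nu(X)\ge\nu(Y)+\nu(F)$. The choice $(i,j)=(d,n)$ gives the product formula. ∎
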